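\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
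\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\frs}{{\mathfrak s}}
\newcommand{\ffrm}{{\mathfrak m}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frC}{{\mathfrak C}}

\title{Modular elliptic curves and $\GL_2(\bbF_p)$-representations\\ over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an elliptic curve over an arbitrary number field is modular if its $j$-invariant is totally real, or if it is a $\bbQ$-curve. It follows that, for any number field $K$ and any prime $p$, a representation $\Gal(\overline K/K)\to\GL_2(\bbF_p)$ of cyclotomic determinant comes from a modular elliptic curve over an extension of $K$ which is linearly disjoint from any given one, and soluble if $p\le3$. The main step is to prove that a Hilbert modular form of weight $2$ which has a base change to every totally real extension has a base change to every finite extension.
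\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the modularity of elliptic curves over number fields which are neither totally real nor CM. We call an elliptic curve $E$ over a number field $L$ \emph{modular} if it has complex multiplication, or if there is a cuspidal automorphic representation $\Pi$ of $\GL_2(\bbA_L)$ of weight $2$ such that $L(E,s)$ and $L(\Pi,s-1/2)$ have the same Euler factor at all but finitely many places.

Allen, Khare and Thorne \cite{AKT23} constructed many modular elliptic curves over CM fields not containing $\zeta_5$. Our main theorem makes no assumption on the base field.

\begin{theorem}\label{thm_curves}
Let $L$ be any number field and let $E$ be an elliptic curve over $L$. Suppose that $j(E)$ is totally real, or that $E$ is a $\bbQ$-curve. Then $E$ is modular.
\end{theorem}

In particular, every elliptic curve over $\bbQ$ is modular over every number field. (A $\bbQ$-curve is an elliptic curve which is geometrically isogenous to each of its Galois conjugates.)

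The central result of \cite[\S9]{AKT23} is that, for $p\le5$, a mod $p$ representation of cyclotomic determinant over such a CM field comes from a modular elliptic curve over a soluble extension avoiding a given field. We obtain a statement of this kind for all number fields and all primes.

\begin{theorem}\label{thm_residual}
Let $K$ be any number field, let $p$ be any prime, and let $\overline\rho:G_K\to\GL_2(\bbF_p)$ be a continuous homomorphism of cyclotomic determinant. Let $K^{\mathrm{avoid}}/K$ be a finite Galois extension. Then there are an extension $L/K$ of degree $p(p^2-1)$, linearly disjoint from $K^{\mathrm{avoid}}$, and a modular elliptic curve $E$ over $L$, without complex multiplication, such that $\overline\rho_{E,p}\cong\overline\rho|_{G_L}$. If $p\le3$, the Galois closure of $L/K$ is soluble.
\end{theorem}

The extension $L/K$ is not Galois in general. Another consequence of Theorem \ref{thm_curves} is the meromorphic continuation of the twist $L(E,\sigma,s)$ by an arbitrary Artin representation $\sigma$ (Corollary \ref{cor_artin}).

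The results of \cite{AKT23} have been strengthened several times. Caraiani and Newton \cite{CN} proved that $100\%$ of elliptic curves over a Galois CM field without $\zeta_5$ are modular. A recent manuscript of OpenAI \cite{OAI} treats all elliptic curves over imaginary quadratic fields. Whitmore \cite{Whi}, building on \cite{BCGP}, obtained a positive proportion over quadratic extensions of totally real fields. All of these works use automorphy lifting theorems, and so need Galois representations attached to automorphic forms over the base field. These are not known to exist over a general number field. Base change for $\GL_2$ gives further cases: it is available for cyclic extensions \cite{Lan80}, for cubic extensions \cite{JPSS}, and, for classical newforms, for totally real fields \cite{Die15}. None of this reaches, say, a general quintic field with a complex place. We deduce Theorem \ref{thm_curves} from the following result.

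\begin{theorem}\label{thm_bc}
Let $F$ be a totally real field and let $\pi$ be a cuspidal automorphic representation of $\GL_2(\bbA_F)$ of weight $2$, not of CM type. Suppose that $\pi$ has a weak base change to every totally real finite extension of $F$. Then $\pi$ has a weak base change to every finite extension $L/F$. It is the local base change of $\pi$ at every place of $L$, except perhaps at those above a place where $\pi$ is supercuspidal.
\end{theorem}

The proof treats all extensions of degree $m$ at once. For each monic separable $f\in F[z]$ of degree $m$, consider the Whittaker expansion of the putative base change of $\pi$ to $F[z]/(f)$. Adding these up gives a distribution $S_m$ on the space $\frs_m$ of triples $(X,u,u^*)$, formed of an $m\times m$ matrix, a column vector and a row vector. Base change in degree $m$ amounts to the invariance of $S_m$ under the Fourier transform $\cF_2$ in $(u,u^*)$. The key point is that base change in degrees \emph{less than} $m$ makes $S_m$ invariant under the Fourier transform $\cF_1$ in $X$. The two transforms commute, so the defect $S_m-S_m\circ\cF_2$ is invariant under $\cF_1$. By hypothesis it vanishes where $X$ has real eigenvalues. An uncertainty principle at the real places then shows that the defect for $L$ is so small that it can be corrected.

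The space $\frs_m$ and its twisted orbital integrals are those of Jacquet and Rallis \cite{JR}. The use of partial Fourier transforms and of the Weil representation on $\frs_m$ is due to W.~Zhang \cite{Zha14,Zha21}, and our passage from $m$ to $m-1$ is modelled on these papers and on Beuzart-Plessis's proof of the Jacquet--Rallis fundamental lemma \cite{BP21}. In our setting the twisting character is assembled from the local parameters of $\pi$ and is not automorphic. Its local components are not all unitary, because $\pi$ has discrete series components. Dealing with these takes up \S\ref{subsec_good} and \S\ref{sec_real}.

One would like to prove that every elliptic curve over every number field is modular, and we do not achieve this. When $L$ is not totally real, the curves in Theorem \ref{thm_curves} are sparse, so it complements the density theorems of \cite{AKT23,CN} and does not contain them. There are two obstacles. The invariance under $\cF_1$ requires the same $\pi$ for every $f$, so $E$ cannot vary in a family. And we need an open set of polynomials for which base change is known, which totally real fields provide and CM fields do not.

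\subsection*{Structure of this paper}

Sections \ref{sec_local} and \ref{sec_real} are local. In \S\ref{sec_sum} we prove the invariance of $S_m$ under $\cF_1$, and in \S\ref{sec_deduction} we deduce Theorem \ref{thm_bc}. The applications are in \S\ref{sec_application}. They need the modularity of elliptic curves over totally real fields, which we derive in Appendix \ref{sec_appendix} from the prime switch of \cite{OAI}.

\subsection{Notation}

A cuspidal automorphic representation of $\GL_2$ has \emph{weight $2$} if its archimedean components have the infinitesimal character of the trivial representation. A \emph{weak base change} of $\pi$ to $L$ is a cuspidal automorphic representation of $\GL_2(\bbA_L)$ which is the local base change of $\pi$ at all infinite and almost all finite places. It is \emph{strong} if this holds at all places.

If $\pi$ is as in Theorem \ref{thm_bc}, it is tempered \cite{Bla06}, and its Galois representation $r_\iota(\pi)$ is irreducible on every open subgroup. So no base change of $\pi$ is isomorphic to a non-trivial twist of itself. A weak base change of $\pi$ to a totally real field is strong, by local-global compatibility \cite{Car86,Tay89}.

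We write $a(y)=\diag(y,1)$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. We write $\psi$ for the standard additive character of $\bbA_F/F$, and for its local components; at real places $\psi(x)=e^{2\pi ix}$. Additive characters are extended to \'etale algebras by the trace. Multiplicative characters, including $|\cdot|$, are extended by the norm; thus $|y|=y\overline y$ on $\bbC$. Fourier transforms use self-dual measures, and $\cS$ denotes the Schwartz--Bruhat space. Archimedean representations are smooth Fr\'echet representations of moderate growth.

\section{Orbital integrals}\label{sec_local}

In this section $k$ is $\bbR$ or a $p$-adic field. We fix characters $\mu_1,\mu_2$ of $k^\times$, put $\chi=\mu_1/\mu_2$, and assume that we are in one of two cases.
\begin{itemize}
\item The \emph{unitary case}: $k$ is $p$-adic and $\mu_1,\mu_2$ are unitary.
\item The \emph{special case}: $\mu_1=\eta|\cdot|^{1/2}$ and $\mu_2=\eta|\cdot|^{-1/2}$ with $\eta$ unitary, and $\eta=1$ if $k=\bbR$.
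\end{itemize}

\subsection{Whittaker functions}

Let $A$ be an \'etale $k$-algebra. Let $\pi(A)$ be the irreducible generic subrepresentation of the principal series of $\GL_2(A)$ induced from $\mu_1\otimes\mu_2$, taken in its Whittaker model. It is the local base change of $\pi(k)$, and $\pi(\bbR)$ is the discrete series of weight $2$. For $\varphi\in\cS(A^2)$ and $y\in A^\times$ put
\begin{align*}
K_\varphi(y)&=|y|^{1/2}\mu_2(y)\int_{A^\times}\varphi(t,y/t)\chi(t)\,d^\times t,\\
\widehat\varphi(a,b)&=\int_{A^2}\varphi(a',b')\psi(ab'+a'b)\,da'db'.
\end{align*}
We use the following facts from \cite[\S\S1, 3, 5, 6]{JL70}, applied to each factor of $A$.
\begin{itemize}
\item There is a continuous surjection $\varphi\mapsto W_\varphi$ from $\cS(A^2)$ onto the Whittaker model of the principal series, with $W_\varphi(a(y))=K_\varphi(y)$ and $W_{\widehat\varphi}=wW_\varphi$. The \emph{Kirillov function} $K_\varphi$ determines $W_\varphi$.
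\item In the unitary case $W_\varphi\in\pi(A)$ for all $\varphi$, and $w$ preserves the norm of Kirillov functions in $L^2(A^\times,d^\times y)$.
\item In the special case, if $A$ is a field, the image of $W_\varphi$ in the one-dimensional quotient of the principal series is $\int\varphi(t,0)\,dt$. Hence, for any $A$, we have $W_\varphi\in\pi(A)$ if and only if the continuous function $y\mapsto\int_A\varphi(t,y/t)\,dt$ vanishes on $A-A^\times$.
\end{itemize}
We write $\cS^0(A^2)$ for the closed subspace of those $\varphi$ with $W_\varphi\in\pi(A)$. It is stable under $\varphi\mapsto\widehat\varphi$.

\subsection{Fibres and slices}

Let $\frs_m$ be the space of triples $\xi=(X,u,u^*)$, where $X\in M_m(k)$, $u$ is a column vector and $u^*$ is a row vector. For $m=0$ it is a point. The group $G=\GL_m(k)$ acts by $h\xi=(hXh^{-1},hu,u^*h^{-1})$. Let $B_m$ be the affine space of pairs $\mathbf b=(f,g)$ of polynomials, with $f$ monic of degree $m$ and $\deg g<m$. There is an invariant map $\frs_m\to B_m$ given by
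\[ f(z)=\det(z-X),\qquad g(z)/f(z)=u^*(z-X)^{-1}u. \]
Let $\delta(\xi)$ be the determinant with columns $u,Xu,\dots,X^{m-1}u$, and $\delta^*(\xi)$ the determinant with rows $u^*,u^*X,\dots,u^*X^{m-1}$. Then $\Delta=\delta\delta^*$ is, up to sign, the resultant of $f$ and $g$.

The points above $\mathbf b$ with $\delta\ne0$ form a single free $G$-orbit. It contains a unique point $\xi_{\mathbf b}$ for which $u,Xu,\dots,X^{m-1}u$ is the standard basis. For $\Phi\in\cS(\frs_m)$ we set
\[ O_\Phi(\mathbf b)=\int_G\Phi(h\xi_{\mathbf b})\chi(\det h)\,dh,\qquad
I_\Phi(\mathbf b)=|\Delta(\mathbf b)|^{1/2}\mu_2(\Delta(\mathbf b))\,O_\Phi(\mathbf b). \]
Here $\GL_m(\cO_k)$ has volume $1$ if $k$ is $p$-adic. We consider $I_\Phi$ only where $\Delta\ne0$. There the orbit is closed and the integral converges absolutely.

Let $\cF_1$ be the Fourier transform in $X$, with kernel $\psi(\tr XX')$. Let $\cF_2$ be the Fourier transform in $(u,u^*)$, with kernel $\psi(u^*u'+u'^*u)$. They commute with each other and with $G$, and $\cF_1^4=\cF_2^4=1$.

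We will integrate over quotients $G/H$ which are closed orbits in a vector space. In each case we fix a section $s:G/H\to G$. If $k$ is $p$-adic, we take it continuous, and mapping the image of $\GL_m(\cO_k)$ into $\GL_m(\cO_k)$. If $k=\bbR$, we take it measurable, smooth near the identity coset, and with $s$ and $s^{-1}$ of polynomial growth. (The minimum of $\|h\|+\|h^{-1}\|$ on a coset is semi-algebraic and locally bounded, so has polynomial growth.)

First we fix $f$. Let $A$ be an \'etale algebra of degree $m$. A choice of basis identifies $A$ with the column vectors and embeds it in $M_m(k)$; the trace form identifies it with the row vectors. For a generator $x$ of $A$ put
\[ \Phi_x(a,b)=\int_{G/A^\times}\Phi(s\cdot(x,a,b))\chi(\det s)\,ds\qquad(a,b\in A). \]
Then $\Phi_x\in\cS(A^2)$ depends continuously on $(\Phi,x)$, and is locally constant in $x$ if $k$ is $p$-adic. Up to a non-zero scalar, $W_{\Phi_x}$ does not depend on the choices. We call $\Phi$ \emph{good} if $\Phi_x\in\cS^0(A^2)$ for all $A$ and $x$. In the unitary case every $\Phi$ is good.

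\begin{lemma}\label{lem_fibres}
Let $f$ be the characteristic polynomial of $x$.
\begin{enumerate}
\item There is a constant $C\ne0$ such that $I_\Phi(f,g)=C\,K_{\Phi_x}(g(x)/f'(x))$ for all $\Phi$ and all $g$ prime to $f$.
\item We have $(\cF_2\Phi)_x=\widehat{\Phi_x}$. In particular $\cF_2$ preserves good functions.
\item In the special case, $O_\Phi(f,g)$ converges absolutely whenever $f$ is separable, and is continuous in $(\Phi,f,g)$ there. The function $\Phi$ is good if and only if $O_\Phi(f,g)=0$ whenever $f$ is separable and $\Delta(f,g)=0$.
\item If $k$ is $p$-adic, every vector of $\pi(A)$ is $W_{\Phi_x}$ for some good $\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The point $(x,1,y)$ lies above $(f,g)$, where $y=g(x)/f'(x)$. At this point $\delta$ is non-zero and independent of $y$, and $\Delta=\disc(f)N(y)$. So $O_\Phi(f,g)$ is a non-zero constant times $\int\Phi_x(t,y/t)\chi(t)\,d^\times t$. This gives 1. It also gives 3, since polynomials near $f$ are the characteristic polynomials of elements near $x$. Part 2 holds because $\cF_2$ commutes with $G$.

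For 4, let $\varphi\in\cS^0(A^2)$ and let $U$ be a small compact open neighbourhood of $x$. Then $(s,x')\mapsto sx's^{-1}$ embeds $G/A^\times\times U$ as an open set of matrices. Choose $\beta\in C_c^\infty(G/A^\times)$ of integral $1$. Put $\Phi(s\cdot(x',a,b))=\beta(s)\chi(\det s)^{-1}\varphi(a,b)$ for $x'\in U$, and $\Phi=0$ elsewhere. Then $\Phi_{x'}=\varphi$ for $x'\in U$, and $\Phi$ vanishes above all other characteristic polynomials.
\end{proof}

Next we fix $u^*u$. Let $m\ge1$, let $e$ be the last basis vector and $e^*$ its transpose, and let $G_1=\GL_{m-1}(k)$ be their stabilizer. To $\xi_1=(X_1,u_1,u_1^*)\in\frs_{m-1}$, $c\in k$ and $n\in k^\times$ attach
\[ \xi(\xi_1,c,n)=\left(\begin{pmatrix}X_1&u_1\\u_1^*&c\end{pmatrix},\,e,\,ne^*\right)\in\frs_m. \]
If $\xi_1$ lies above $\mathbf b_1=(f_1,g_1)$, then this point lies above $\mathbf b=(f,g)$, where
\begin{equation}\label{eq_euclid}
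f=(z-c)f_1-g_1,\qquad g=nf_1.
\end{equation}
This identifies $B_{m-1}\times k\times k^\times$ with the locus $\deg g=m-1$ in $B_m$. Define the \emph{slices} of $\Phi$ by
\[ \Phi_{c,n}(\xi_1)=\chi(-1)^{m-1}|n|^{m/2}\mu_2(n)^m\int_{G/G_1}\Phi(s\cdot\xi(\xi_1,c,n))\chi(\det s)\,ds. \]
This is a Schwartz function of $(\xi_1,c)$, depending continuously on $n$.

\begin{lemma}\label{lem_slices}
\begin{enumerate}
\item We have $\Delta(\mathbf b)=n^m\Delta(\mathbf b_1)$, and $I_\Phi(\mathbf b)=I_{\Phi_{c,n}}(\mathbf b_1)$ if $\Delta(\mathbf b)\neq0$. Whenever $O_\Phi(\mathbf b)$ converges absolutely, it is a non-zero multiple of $O_{\Phi_{c,n}}(\mathbf b_1)$.
\item We have $(\cF_1\Phi)_{c,n}=\int_k\cF_2\cF_1(\Phi_{c',n})\psi(cc')\,dc'$.
\item Every function $\Theta\in C_c^\infty(\frs_{m-1}\times k\times k^\times)$ is the family of slices of some $\Phi\in C_c^\infty(\frs_m)$ which is supported in $G\cdot\xi(\operatorname{supp}\Theta)$.
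\end{enumerate}
\end{lemma}
\begin{proof}
Column and row operations show that at $\xi(\xi_1,c,n)$ we have $\delta=(-1)^{m-1}\delta(\xi_1)$ and $\delta^*=(-1)^{m-1}n^m\delta^*(\xi_1)$. Part 1 follows on integrating first over $G_1$.

For 2, note that $\cF_1$ commutes with $G$, and that the trace pairing of two block matrices is $\tr X_1X_1'+u_1^*u_1'+u_1'^*u_1+cc'$.

For 3, use $(s,\xi_1,c,n)\mapsto s\cdot\xi(\xi_1,c,n)$ as coordinates for $s$ near the identity coset. Multiply $\Theta$ by a bump function of $s$ of integral $1$, and divide by the characters appearing in the definition of the slices.
\end{proof}

\subsection{Good functions}\label{subsec_good}

\begin{proposition}\label{prop_good}
If $\Phi$ is good, then so are its slices, and so is $\cF_1\Phi$.
\end{proposition}
\begin{proof}
We may assume that we are in the special case. We claim that $\Phi$ is good if and only if both of the following hold:
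\begin{itemize}
\item[(a)] every slice $\Phi_{c,n}$ is good;
\item[(b)] the function $\phi(X)=\int\Phi(X,u,0)\,du$ on $M_m(k)$ has integral zero over every regular semisimple conjugacy class.
\end{itemize}
We use the criterion of Lemma \ref{lem_fibres}(3). Condition (b) says that $O_\Phi(f,0)=0$ for all separable $f$. Among the pairs $(f,g)$ with $\Delta=0$ and $g\ne0$, let $Z_1$ consist of those with $f$ separable, and $Z_2$ of those with $g$ separable of degree $m-1$. It remains to see that (a) is equivalent to the vanishing of $O_\Phi$ on $Z_1$.

A point of $Z_1$ or $Z_2$ has the form $(qf_2,qg_2)$ with $q$ irreducible of degree at most $m-1$. Perturbing $f_2$ and $g_2$ shows that $Z_1\cap Z_2$ is dense in both $Z_1$ and $Z_2$. Now $O_\Phi(\mathbf b)$ is continuous on $Z_1$, and $O_{\Phi_{c,n}}(\mathbf b_1)$ is continuous on $Z_2$. They have the same zeros on $Z_1\cap Z_2$, by Lemma \ref{lem_slices}(1). This proves the claim.

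We now show by induction on $m$ that $\cF_1$ preserves good functions. It preserves (a) by Lemma \ref{lem_slices}(2), the induction hypothesis and Lemma \ref{lem_fibres}(2). It replaces $\phi$ by its Fourier transform. By theorems of Harish-Chandra \cite{HC65,HC99}, the Fourier transform of a regular semisimple orbital integral is integration against a locally integrable invariant function. So Weyl's integration formula shows that (b) is preserved too.
\end{proof}

\subsection{Auxiliary conditions}\label{subsec_aux}

Suppose that we are in the unitary case. Call $(f,g)$ \emph{strongly regular} if $\Delta\ne0$, $\deg g=m-1$, and both $f$ and $g$ are separable. We define a finite list $\frC_m$ of linear conditions on $\Phi\in\cS(\frs_m)$. The list $\frC_0$ is empty, and for $m\geq1$ the list $\frC_m$ consists of the following:
\begin{itemize}
\item $I_\Phi$ vanishes at the points which are not strongly regular;
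\item $I_{\cF_1\Phi}$ vanishes at the points which are not strongly regular;
\item for each $\cC\in\frC_{m-1}$, the condition that every slice of $\Phi$ satisfies $\cC$.
\end{itemize}

\begin{proposition}\label{prop_aux}
For each $\cC\in\frC_m$ there is a function $\Phi$ satisfying $\cC$ such that $I_\Phi(f,g)\ne0$ for some $g$ and some $f$ with $m$ distinct roots in $k$.
\end{proposition}
\begin{proof}
Give $B_m$ the measure $d\lambda_m=df\,dg/|\Delta|$, and let $\|\Phi\|\in[0,\infty]$ be the $L^2$-norm of $I_\Phi$. For fixed separable $f$, the measure $dg/|\Delta|$ is a Haar measure on $(k[z]/(f))^\times$. So $\|\cF_2\Phi\|=\|\Phi\|$ by Lemma \ref{lem_fibres}.

From (\ref{eq_euclid}) we get $df\,dg=|n|^{m-1}df_1\,dg_1\,dc\,dn$, so $d\lambda_m=d\lambda_{m-1}\,dc\,dn/|n|$. Hence
\[ \|\Phi\|^2=\int\|\Phi_{c,n}\|^2\,dc\,dn/|n|. \]
Lemma \ref{lem_slices}(2), the Plancherel formula in $c$ and induction now give $\|\cF_1\Phi\|=\|\Phi\|$.

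We claim that for each $\cC$ the square-integrable $I_\Phi$ with $\Phi$ satisfying $\cC$ are dense in $L^2(B_m)$. As $G$ acts freely where $\Delta\ne0$, every locally constant compactly supported function on the strongly regular locus is an $I_\Phi$. This proves the claim for the first condition. It also shows that $\cF_1$ induces a unitary automorphism of $L^2(B_m)$, which proves the claim for the second. For the others it follows by induction from Lemma \ref{lem_slices}(1) and (3). The proposition follows, since the pairs with $f$ split and separable form a set of positive measure.
\end{proof}

\section{An uncertainty principle at the real places}\label{sec_real}

In this section $k=\bbR$. The representation $\pi(\bbC)$ is isomorphic to the quotient of $C^\infty(\bbP^1(\bbC))$ by the constants, with $\GL_2(\bbC)$ acting by M\"obius transformations. The quotient map is given by the Jacquet integral. It sends $\phi\in\cS(\bbC)\subset C^\infty(\bbP^1(\bbC))$ to the vector with Kirillov function
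\begin{equation}\label{eq_jacquet}
y\mapsto|y|\int_\bbC\phi(z)\psi(yz)\,dz.
\end{equation}

Call $\Psi\in\cS(\frs_m)$ \emph{hyperbolic} if it has the following two properties.
\begin{itemize}
\item $\Psi(Y,\cdot,\cdot)$ vanishes for $Y$ outside a compact set of matrices with $m$ distinct real eigenvalues.
\item For each $Y$ in that set, $\Psi(Y,\cdot,\cdot)$ lies in $\cS^0(\bbR[Y]^2)$, the column vectors being identified with $\bbR[Y]$ as an $\bbR[Y]$-module.
\end{itemize}
Hyperbolic functions are good. They are preserved by $\cF_2$ and by multiplication by smooth functions of $Y$.

For an \'etale $\bbR$-algebra $A$, let $\cU(A)$ be the closed span of the vectors $a(t)W_{\Phi_x}$, where $t\in A^\times$, $x$ generates $A$, and $\cF_1\Phi$ is hyperbolic. By Proposition \ref{prop_good} it is a subspace of $\pi(A)$. It is stable under $w$, by Lemma \ref{lem_fibres}(2).

\begin{proposition}\label{prop_real}
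Write $A=\prod_iA_i$ as a product of fields. Then $\cU(A)$ contains every tensor $\otimes_iW_i$ such that $W_i$ lies in the image of $C_c^\infty(\bbP^1(\bbC)-\{0,\infty\})$ whenever $A_i=\bbC$.
\end{proposition}

Clearly $\cU(\bbR)=\pi(\bbR)$. So the proposition follows from the next two lemmas.

\begin{lemma}
The space $\cU(A)$ contains $\otimes_i\,\cU(A_i)$.
\end{lemma}
\begin{proof}
Let $x_i$ generate $A_i$ and let $\Psi_i=\cF_1\Phi_i$ be hyperbolic. It is enough to show that $\otimes_iW_{(\Phi_i)_{x_i}}\in\cU(A)$. Translating $\Psi_i$ by a scalar matrix multiplies $(\Phi_i)_{x_i}$ by a non-zero constant. We may therefore assume that the eigenvalues occurring in the supports of the different $\Psi_i$ lie in disjoint intervals.

Let $M=\prod\GL_\bbR(A_i)\subset G$ be the block diagonal subgroup, $\ffrm$ its Lie algebra, and $\ffrm^\perp$ the space of matrices with zero diagonal blocks. The map $(Z,Y)\mapsto e^ZYe^{-Z}$ is an open embedding for $Z\in\ffrm^\perp$ small and $Y\in\ffrm$ near the support of $\otimes\Psi_i$. Choose a bump function $\beta$ of small support with $\beta(0)=1$, and put
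\[ \Psi(e^Z\cdot(Y,u,u^*))=\beta(Z)\,(\otimes_i\Psi_i)(Y,u,u^*). \]
This is hyperbolic. Put $\Phi=\cF_1^{-1}\Psi$. By Fourier inversion, for $X\in\ffrm$,
\begin{equation}\label{eq_restrict}
\int_{\ffrm^\perp}\Phi(X+Z,u,u^*)\,dZ=(\otimes_i\Phi_i)(X,u,u^*).
\end{equation}
Let $H\in A$ have distinct real coordinates, put $x=(x_i)$, and let $\Phi^r$ be the translate $\Phi(X-rH,u,u^*)$. Then $\cF_1\Phi^r$ is hyperbolic, and $x+rH$ generates $A$ for large real $r$. We show that suitable multiples of $W_{(\Phi^r)_{x+rH}}$ converge to $\otimes_iW_{(\Phi_i)_{x_i}}$ as $r\to\infty$.

Let $N$ be the block upper unipotent group, with Lie algebra $\frn$. Represent the points of $G/A^\times$ as $\kappa\nu s$, where $\kappa\in\mathrm O(m)/(\mathrm O(m)\cap M)$, $\nu\in N$ and $s\in M/A^\times$. The invariant measure is $d\kappa\,d\nu\,ds$. Put $X=sxs^{-1}$, and define $U\in\frn$ by
\[ \nu(X+rH)\nu^{-1}=X+rH+U. \]
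The Jacobian of $\nu\mapsto U$ is $|\det\ad(x+rH)|_\frn|$, which depends only on $r$. By Cramer's rule, $\nu$ and $\nu^{-1}$ are bounded by a polynomial in $\|X\|+\|U\|$, uniformly for large $r$, and $\nu\to1$ when $X,U$ are fixed and $r\to\infty$. Up to a constant depending on $r$, the integral to be studied is
\begin{equation}\label{eq_limit}
\int\Phi(\widetilde X,\ \kappa\nu s\,a,\ b\,(\kappa\nu s)^{-1})\,|\det s|\,d\kappa\,dU\,ds,
\end{equation}
where $\widetilde X=\kappa(X+rH+U)\kappa^{-1}-rH$.

Let $P=\kappa^{-1}H\kappa-H$. This is a symmetric matrix whose Euclidean norm is comparable to the distance from $\kappa$ to the identity coset. We claim that
\begin{equation}\label{eq_dominate}
r\|P\|+\|U\|+\|X\|\ll1+\|\widetilde X\|.
\end{equation}
Indeed $\|\widetilde X\|=\|X+U-rP\|$. Looking below the diagonal blocks, and then above them, bounds $U$ and the $\ffrm^\perp$-component of $rP$. Next, $\tr(HX)=\tr(Hx)$ is constant, and $\tr(HP)=-\|P\|^2/2$ because $\|H+P\|=\|H\|$. So pairing with $H$ bounds $r\|P\|^2$. The $\ffrm$-component of $P$ is $O(\|P\|^2)$, since the $\mathrm O(m)$-orbit of $H$ is a compact manifold whose tangent space at $H$ lies in $\ffrm^\perp$. This bounds $rP$, and hence $X$.

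By (\ref{eq_dominate}), the $\kappa$ outside a fixed neighbourhood of the identity coset contribute $O(r^{-d})$ to (\ref{eq_limit}) for every $d$. Inside it write $\kappa=e^{Z/r}$, with $Z\in\ffrm^\perp$ skew-symmetric. Then $\widetilde X\to X+U+[Z,H]$, and $(Z,U)\mapsto U+[Z,H]$ is an isomorphism onto $\ffrm^\perp$. The bound (\ref{eq_dominate}) allows us to apply dominated convergence in each seminorm of $\cS(A^2)$. By (\ref{eq_restrict}), the integral (\ref{eq_limit}), multiplied by $r^{\dim\frn}$, converges to a non-zero multiple of $\otimes_i(\Phi_i)_{x_i}$.
\end{proof}

\begin{lemma}
The space $\cU(\bbC)$ contains the image of $C_c^\infty(\bbP^1(\bbC)-\{0,\infty\})$.
\end{lemma}
\begin{proof}
Here $m=2$. Choose $\alpha\in C_c^\infty(\bbR^\times)$, and $\beta\in C_c^\infty(\bbR^2)$ supported off the diagonal. Choose a non-zero, non-negative $\varphi\in C_c^\infty(\bbR^2)$ supported where $ab<0$. Let $\Psi$ be given by Lemma \ref{lem_slices}(3), with slices
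\[ \Psi_{c,n}(c_1,a,b)=\alpha(n)\beta(c_1,c)\varphi(a,b/\epsil)\qquad(\epsilon>0). \]
For small $\epsilon$ it is supported where $\Delta\ne0$ and the matrix has distinct real eigenvalues, so it is hyperbolic. Let $\Phi=\cF_1^{-1}\Psi$, and write $\check\beta$ for the inverse Fourier transform of $\beta$. By Lemma \ref{lem_slices},
\[ I_\Phi\big((z-c)(z-c_1)-n_1,\ n(z-c_1)\big)=\alpha(n)\,\check\beta(c_1,c)\,K_{\widehat\varphi}(\epsilon n_1). \]
In the Kirillov model of $\pi(\bbR)$, the element $w$ acts by the Hankel transform
\[ K_{\widehat\varphi}(y)=-2\pi\int_{yy'>0}K_\varphi(y')\sqrt{yy'}\,J_1(4\pi\sqrt{yy'})\,\frac{dy'}{|y'|}. \]
So on $y\le0$ the function $K_{\widehat\varphi}(y)/y$ is smooth, has bounded derivatives of all orders, and is non-zero at $0$.

Take $x=i$, so that $c=-c_1$ and $n_1=-(1+c_1^2)$. The coordinate of Lemma \ref{lem_fibres}(1) is $y=n(1+ic_1)/2$, and $n_1=-4y\overline y/n^2$. Divide by $\epsilon$ and let $\epsilon\to0$. Using (\ref{eq_jacquet}), we find that $\cU(\bbC)$ contains the image of the function in $\cS(\bbC)$ whose Fourier transform is
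\begin{equation}\label{eq_test}
\alpha_1(\re y)\,\theta(\im y/\re y).
\end{equation}
Here $\alpha_1\in C_c^\infty(\bbR^\times)$ is arbitrary, and $\theta(t)=\check\beta(t,-t)$ is an arbitrary function whose Fourier transform lies in $C_c^\infty(\bbR-\{0\})$.

Let $\cD$ be a continuous functional on $\pi(\bbC)$ which kills $\cU(\bbC)$, viewed as a distribution on $\bbP^1(\bbC)$. By the Hahn--Banach theorem, it suffices to show that $\cD$ is supported on $\{0,\infty\}$. Let $\cD_1$ be the tempered distribution on $\bbC$ obtained from $\cD|_{\cS(\bbC)}$ by Fourier transform.

For fixed $\alpha_1$, the value of $\cD_1$ on (\ref{eq_test}) is a tempered distribution in $\theta\in\cS(\bbR)$ whose Fourier transform is supported at $0$. So it is a polynomial, of degree less than some $d$ depending only on the order of $\cD_1$. It follows that $(\partial/\partial\im y)^d\cD_1=0$ away from the line $\re y=0$.

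As $\cU(\bbC)$ is stable under $a(\bbC^\times)$, the same holds after any rotation. Near each point of $\bbC^\times$, the distribution $\cD_1$ is therefore killed by powers of two independent constant vector fields. So it is a polynomial on $\bbC^\times$. Thus $\cD_1$ is the sum of a polynomial and a distribution supported at $0$, and the same is true of $\cD|_\bbC$.

In particular $\cD=Q(z)\,dz$ on $\bbC^\times$, for a polynomial $Q$ in $z$ and $\overline z$. As $\cU(\bbC)$ is stable under $w$, the function $Q(-1/z)(z\overline z)^{-2}$ is also a polynomial. It tends to zero at infinity, so $Q=0$.
\end{proof}

\section{A summation formula}\label{sec_sum}

Let $F$ and $\pi$ be as in Theorem \ref{thm_bc}, and assume that $\pi$ has no supercuspidal component. Then each $\pi_v$ is the representation $\pi(F_v)$ of \S\ref{sec_local} for a pair of characters $(\mu_{1,v},\mu_{2,v})$, which we fix. For an \'etale $F$-algebra $A$ let $\pi_A=\otimes'_v\,\pi(A\otimes F_v)$. Define linear forms on $\pi_A$ by
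\[ \ell_A(W)=\sum_{y\in A^\times}W(a(y)),\qquad D_A(W)=\ell_A(W)-\ell_A(wW). \]
They are continuous in the archimedean component of $W$. The form $\ell_A$ is invariant under the upper triangular matrices in $\GL_2(A)$, and $D_A$ is invariant under $a(A^\times)$. If $\pi$ has a strong base change to each factor of $A$, then $\ell_A(W)$ is the value of a cusp form at the identity, and so $D_A=0$.

For $\Phi=\otimes\Phi_v\in\cS(\frs_m(\bbA_F))$ we put
\[ S_m(\Phi)=\sum_{\substack{(f,g)\in B_m(F)\\ \Delta\ne0,\ f\text{ separable}}}\ \prod_vI_{\Phi_v}(f,g). \]
Almost all $\Phi_v$ are the characteristic function of $\frs_m(\cO_{F_v})$, which we call \emph{basic}. At almost all places the basic function is fixed by $\cF_1$ and $\cF_2$, and its slices are basic for $c$ integral and $n$ a unit.

\begin{lemma}
The sum converges absolutely and defines a tempered distribution.
\end{lemma}
\begin{proof}
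If $\xi=h\xi_{\mathbf b}$, then $h$ and $\mathbf b$ are polynomial functions of $\xi$, and $\det h=\Delta(\mathbf b)/\delta^*(\xi)$. Haar measure on $G$ is a constant multiple of $|\det h|^{-m}$ times additive measure. So at a finite place $I_{\Phi_v}$ has bounded support and $|I_{\Phi_v}|\le C_v|\Delta|_v^{-m-2}$.

At almost all places the support is integral and we may take $C_v=1$. Indeed, the constant in the Haar measure is then less than $4$, and $|I_{\Phi_v}|\le1$ where $\Delta$ is a unit. At a real place we get $|I_{\Phi_v}|\le C_{v,d}|\Delta|_v^{-m-2}(1+\|\mathbf b\|)^{-d}$ for each $d$, where $C_{v,d}$ is a Schwartz seminorm of $\Phi_v$. Now use the product formula.
\end{proof}

Call $\Phi$ good if every $\Phi_v$ is good. In that case, for separable $f$ and $A_f=F[z]/(f)$, Lemma \ref{lem_fibres} shows that $I_{\Phi_v}(f,\cdot)$ is the Kirillov function of a vector in $\pi(A_f\otimes F_v)$. For almost all $v$ this is the normalized spherical vector, because the integral matrices with characteristic polynomial $f$ form a single $\GL_m(\cO_{F_v})$-orbit. Let $W_{\Phi,f}\in\pi_{A_f}$ be the tensor product of these vectors. Then
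\begin{equation}\label{eq_defect}
S_m(\Phi)-S_m(\cF_2\Phi)=\sum_fD_{A_f}(W_{\Phi,f}),
\end{equation}
and the sum converges absolutely.

Call $\Phi$ \emph{admissible} if it is good and if, for each $\cC\in\frC_m$, there is a finite place $v$ where $\pi$ is unramified and $\Phi_v$ satisfies $\cC$.

\begin{theorem}\label{thm_sum}
Suppose that $\pi$ has a strong base change to every extension of $F$ of degree less than $m$. Then $S_m(\cF_1\Phi)=S_m(\Phi)$ for every admissible $\Phi$.
\end{theorem}
\begin{proof}
We use induction on $m$; the case $m=0$ is trivial. By the first condition in $\frC_m$, the product $\prod_vI_{\Phi_v}$ vanishes at the rational points which are not strongly regular. So Lemma \ref{lem_slices}(1) gives
\[ S_m(\Phi)=\sum_{n\in F^\times}\sum_{c\in F}S_{m-1}(\Phi_{c,n}). \]
By the second condition, the same holds with $\cF_1\Phi$ in place of $\Phi$. Fix $n$. Then
\begin{align*}
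\sum_cS_{m-1}(\Phi_{c,n})&=\sum_cS_{m-1}(\cF_1(\Phi_{c,n}))\\
&=\sum_cS_{m-1}(\cF_2\cF_1(\Phi_{c,n}))=\sum_cS_{m-1}((\cF_1\Phi)_{c,n}).
\end{align*}
The first equality holds by induction, since the slices are admissible by Proposition \ref{prop_good} and the definition of $\frC_m$. The second is (\ref{eq_defect}) in degree $m-1$, applied to the good function $\cF_1(\Phi_{c,n})$. The third follows from Lemma \ref{lem_slices}(2) and the Poisson summation formula for the Schwartz function $c\mapsto S_{m-1}(\cF_2\cF_1(\Phi_{c,n}))$ on $\bbA_F$.
\end{proof}

\section{Deduction of the base change theorem}\label{sec_deduction}

\begin{theorem}\label{thm_nosc}
Let $\pi$ be as in Theorem \ref{thm_bc}, with no supercuspidal component. Then $\pi$ has a strong base change to every finite extension $L/F$.
\end{theorem}

We prove this by induction on $m=[L:F]$. So we may apply Theorem \ref{thm_sum} in degree $m$. If $T$ is a set of places of $F$, a subscript (resp.\ superscript) $T$ refers to the places of $L$ above (resp.\ not above) $T$.

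\begin{proposition}\label{prop_vanish}
There are a finite set $T$ of finite places of $F$, disjoint from any given finite set, and a non-zero vector $W_T\in\pi_{L,T}$, with the following property. Let $W^T\in\pi_L^T$ be a pure tensor whose component at each complex place lies in the image of $C_c^\infty(\bbP^1(\bbC)-\{0,\infty\})$. Then $D_L(W_T\otimes W^T)=0$.
\end{proposition}
\begin{proof}
Let $T$ consist of two places for each $\cC\in\frC_m$, all unramified for $\pi$ and split completely in $L$. At the first of the two, let $\Phi_v$ be the function given by Proposition \ref{prop_aux}. At the second, let $\cF_2\Phi_v$ be that function. For each $v\in T$ there is then a non-empty open set $\Omega_v$ of generators $x$ of $L\otimes F_v$ on which $W_{(\Phi_v)_x}$ is constant and non-zero. Let $W_T$ be the tensor product of these vectors.

Let $\cN$ be the set of $W_\infty\in\pi_{L,\infty}$ such that $D_L(W_\infty\otimes W_T\otimes W')=0$ for all $W'\in\pi_L^{T,\infty}$. It is a closed subspace. It is stable under $a(t)$ for all $t\in L^\times$ close to $1$ at $T$. By weak approximation it is stable under $a(L_\infty^\times)$.

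At each real place choose $\Phi_v$ with $\cF_1\Phi_v$ hyperbolic, and at the finite places outside $T$ choose any good functions. Then $\Phi$ and $\cF_2\Phi$ are admissible. Theorem \ref{thm_sum} gives
\[ S_m(\Phi)-S_m(\cF_2\Phi)=S_m(\cF_1\Phi)-S_m(\cF_2\cF_1\Phi). \]
Expand both sides by (\ref{eq_defect}). On the right only totally real algebras contribute, and for these $D_{A_f}=0$ by hypothesis. Hence $\sum_fD_{A_f}(W_{\Phi,f})=0$.

At one finite place outside $T$ we may multiply $\Phi_v$ by the characteristic function of a neighbourhood of a given $f$. Shrinking this neighbourhood and using absolute convergence, we get $D_{A_f}(W_{\Phi,f})=0$ for each $f$.

Apply this to the characteristic polynomial of an element $x\in L$ which lies in $\Omega_v$ for all $v\in T$. By Lemma \ref{lem_fibres}(4) we obtain $\otimes_{v|\infty}W_{(\Phi_v)_x}\in\cN$. These $x$ are dense in $L_\infty$, so the same holds for every generator $x$ of $L_\infty$ over $F_\infty$. Therefore $\cN$ contains $\otimes_{v|\infty}\cU(L\otimes F_v)$, and we conclude by Proposition \ref{prop_real}.
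\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_nosc}]
Let $T$ and $W_T$ be as in Proposition \ref{prop_vanish}. Let $U_T\subset\GL_2(L_T)$ be a principal congruence subgroup, of positive level at each place, which fixes $W_T$. Put $\Gamma=\GL_2(L)\cap U_T$.

Let $Y$ be the product of the spaces $\bbP^1(\bbC)$ over the complex places of $L$. Let $V$ be the representation obtained from $\pi_L^T$ by replacing each complex component by $C^\infty(\bbP^1(\bbC))$. For $e=\gamma\infty\in\bbP^1(L)$, with $\gamma\in\GL_2(L)$, define a linear form on $V$ by
\[ \ell_e(W)=\ell_L(\gamma^{-1}(W_T\otimes W)). \]
It does not depend on the choice of $\gamma$, and $\ell_{\gamma e}(\gamma W)=\ell_e(W)$ for $\gamma\in\Gamma$. Once the non-complex components are fixed, $\ell_e$ is a distribution on $Y$. Let $Y_e\subset Y$ be the open set where no coordinate equals the image of $e$.

Proposition \ref{prop_vanish} says that $\ell_\infty=\ell_0$ on $Y_\infty\cap Y_0$. Let $e=\gamma_1\infty$ and $e'=\gamma_20$ with $\gamma_i\in\Gamma$. The matrix formed from the first column of $\gamma_1$ and the second column of $\gamma_2$ lies in $\Gamma$, and sends $(\infty,0)$ to $(e,e')$. So $\ell_e=\ell_{e'}$ on $Y_e\cap Y_{e'}$.

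Any infinite family of the sets $Y_e$ covers $Y$. Varying $e'\in\Gamma0$, we see that the distributions $\ell_e|_{Y_e}$, for $e\in\Gamma\infty$, agree on overlaps. Using a finite partition of unity, we glue them to a $\Gamma$-invariant linear form $\lambda$ on $V$, continuous in the archimedean component.

We claim that $\lambda\neq0$. It agrees with $\ell_\infty$ on the vectors supported in $Y_\infty$. These are stable under the adelic upper unipotent group. Taking Fourier coefficients along this group, we see that if $\lambda=0$ then $(W_T\otimes W)(a(y))=0$ for all such $W$ and all $y\in L^\times$. This is false, because $W_T\ne0$ and $L^\times$ is dense in $L_T^\times$.

By weak approximation, $\Gamma\backslash\GL_2(\bbA_L^T)=\GL_2(L)\backslash\GL_2(\bbA_L)/U_T$. So for $W\in V$ finite under a maximal compact subgroup, $g\mapsto\lambda(gW)$ is an automorphic form; it has moderate growth because $\lambda$ is continuous. Let $\Pi$ be an irreducible subquotient of the representation generated by these forms. Outside $T$, it agrees with $\pi_L$ at the non-complex places, and is a constituent of $C^\infty(\bbP^1(\bbC))$ at the complex ones.

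If $\Pi$ were not cuspidal, it would be a constituent of the representation induced from a pair of Hecke characters. Its infinitesimal character shows that these would be algebraic after a twist by $|\cdot|^{1/2}$. Then $r_\iota(\pi)|_{G_L}$ would be reducible, which it is not. So $\Pi$ is cuspidal, hence generic, and $\Pi^T\cong\pi_L^T$.

Repeat the argument with a set disjoint from $T$. Strong multiplicity one gives $\Pi\cong\pi_L$.
\end{proof}

We remove the hypothesis on supercuspidal components by a standard descent argument (compare \cite[\S3.6]{Ram00}).

\begin{proof}[Proof of Theorem \ref{thm_bc}]
Let $\Sigma$ be the set of places where $\pi$ is supercuspidal. Since local Galois groups are soluble, there are primes $p_1,\dots,p_r$ with the following property. For each $v\in\Sigma$ there is a tower $F_v=k_0\subset\dots\subset k_r$, with $k_i/k_{i-1}$ trivial or cyclic of degree $p_i$, such that the base change of $\pi_v$ to $k_r$ is not supercuspidal. We use induction on $r$. The case $r=0$ is Theorem \ref{thm_nosc}.

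Consider the totally real cyclic extensions $F_j/F$ of degree $p_1$, not contained in $L$, which have completion $k_1$ at each $v\in\Sigma$. By the Grunwald--Wang theorem, we may require $F_j$ to be split at a given place outside $\Sigma$ and not contained in a given number field. Put $L_j=LF_j$. The induction hypothesis, applied to the base change of $\pi$ to $F_j$, gives a cuspidal representation $\Pi_j$ of $\GL_2(\bbA_{L_j})$ which is the local base change of $\pi$ away from $\Sigma$.

We now use cyclic base change and descent \cite{Lan80}. The representation $\Pi_1$ is $\Gal(L_1/L)$-invariant, so descends to a cuspidal representation $\Pi$ of $\GL_2(\bbA_L)$. Suppose $L_j\ne L_1$. Then $\Pi_j$ and the base change of $\Pi$ to $L_j$ become isomorphic over $L_1L_j$. So $\Pi_j$ is the base change of $\Pi\otimes\eta_j$ for a character $\eta_j$ of $\Gal(L_1/L)$.

Fix $L_2\ne L_1$. If $L_j\not\subset L_1L_2$, then $L_1\not\subset L_2L_j$. Hence $\eta_j=\eta_2$, because the base change of $\pi$ to $L_2L_j$ has no self-twist. Every place of $L$ not above $\Sigma$ splits in some such $L_j$. So $\Pi\otimes\eta_2$ is the required base change.
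\end{proof}

\section{Application to modularity of elliptic curves}\label{sec_application}

\begin{proof}[Proof of Theorem \ref{thm_curves}]
We may assume that $E$ does not have complex multiplication. Suppose first that $F=\bbQ(j(E))$ is totally real. Then $E$ is a quadratic twist of the base change of a curve $E_0$ over $F$. By Theorem \ref{thm_totally_real}, $E_0$ is modular over every totally real extension of $F$. Apply Theorem \ref{thm_bc} to the automorphic representation attached to $E_0$, and twist.

Now suppose that $E$ is a $\bbQ$-curve. By \cite{Rib92} and Serre's conjecture \cite{KW09}, it is a geometric isogeny factor of the abelian variety attached to a newform of weight $2$, not of CM type. Let $\pi$ be the corresponding automorphic representation. For a suitable $\iota$, the representations $H^1(E_{\overline L},\overline\bbQ_l)$ and $r_\iota(\pi)$ are isomorphic and irreducible on an open normal subgroup of $G_L$. So on $G_L$ they differ by a twist by a character of finite order. Dieulefait \cite{Die15} proved that a newform of weight at least $2$ has a base change to every totally real field. So Theorem \ref{thm_bc} applies again.
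\end{proof}

If $E_0$ is semistable, the proof shows that the Euler factors of $(E_0)_L$ agree with the automorphic ones at every place.

\begin{corollary}\label{cor_artin}
Let $E/L$ be as in Theorem \ref{thm_curves} and let $\sigma$ be any Artin representation of $G_L$. Then $L(E,\sigma,s)$ continues meromorphically to $\bbC$.
\end{corollary}
\begin{proof}
By Brauer's theorem, this function is a product of integral powers of functions $L(E_{L'},\omega,s)$, with $L'/L$ finite and $\omega$ a character of finite order. Each $E_{L'}$ is modular by Theorem \ref{thm_curves}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_residual}]
Let $E_t$ be a family of elliptic curves over an open subset $U\subset\bbA^1_\bbQ$, with $j(E_t)=t$. Its geometric monodromy group modulo $p$ surjects onto $\SL_2(\bbF_p)/\{\pm1\}$, so equals $\SL_2(\bbF_p)$. Fix an isomorphism $\wedge^2\overline\rho\cong\mu_p$. The scheme of symplectic isomorphisms $\overline\rho\to E_t[p]$ is then a geometrically connected finite \'etale cover of $U_K$ of degree $p(p^2-1)$.

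By Hilbert's irreducibility theorem, there are infinitely many $t\in U(\bbQ)$ whose fibre remains connected over $K^{\mathrm{avoid}}$. Choose one which is not among the finitely many rational CM invariants. Its fibre is the spectrum of a field $L$, and we take $E=(E_t)_L$. This curve is modular by Theorem \ref{thm_curves}. Finally, $L$ lies in the extension of $K$ cut out by $\overline\rho$ and $E_t[p]$, which is soluble if $p\le3$.
\end{proof}

\appendix
\section{Elliptic curves over totally real fields}\label{sec_appendix}

In this appendix we prove the following input to \S\ref{sec_application}. The family of curves and the chain of congruences are those introduced in \cite{OAI} for imaginary quadratic fields. We only observe that they can be used over a totally real field.

\begin{theorem}\label{thm_totally_real}
Every elliptic curve $E$ over a totally real field $F$ is modular.
\end{theorem}

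We use three results.
\begin{enumerate}
\item Let $F'$ be totally real, $l$ an odd prime, and $\rho:G_{F'}\to\GL_2(\overline\bbZ_l)$ a continuous representation which is unramified almost everywhere and de Rham with Hodge--Tate weights $\{0,1\}$. If $\overline\rho$ is automorphic and $\overline\rho|_{G_{F'(\zeta_l)}}$ is absolutely irreducible, then $\rho$ is automorphic (\cite[Theorem 9.3]{KT17}; see \cite[Theorem 2.3]{AKT21}).
\item Every totally odd, absolutely irreducible $G_{F'}\to\GL_2(\bbF_5)$ is automorphic (see \cite[Theorem 1.1]{AKT21}).
\item \cite[\S\S3--4]{OAI} Let $E$ be an elliptic curve over a number field $F$, and let $n\ge3$ be odd. There is a smooth proper family of curves $C_t$ over a non-empty open $U\subset\bbA^1_F$ with the following properties. Each $C_t$ is a $\mu_n$-cover of a quadratic twist $B_t$ of $E$, and the family has an involution $\tau$ which inverts the action of $\mu_n$. The module $H^1(C_t(\bbC),\bbZ)$ is free of rank $2$ over $\bbZ[\mu_n]$. In a suitable basis, the geometric monodromy group contains an upper and a lower unipotent matrix with off-diagonal entries $\pm(2-\gamma-\gamma^{-1})$, where $\gamma$ generates $\mu_n$.
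\end{enumerate}

\begin{proof}
Assume that $E$ does not have complex multiplication. By Serre's open image theorem, there is a prime $p\ge7$ with $\overline\rho_{E,p}(G_F)\supset\SL_2(\bbF_p)$. Take $n=3p$ and $F'=F(\zeta_n+\zeta_n^{-1})$. By Hilbert's irreducibility theorem, choose $t\in U(F)$ such that the image of $G_{F(\zeta_{5n})}$ on $H^1(C_{t,\overline F},\bbZ/5n)$ contains the geometric monodromy group.

The Jacobian of $C_t/\tau$ has an action of $\gamma+\gamma^{-1}$ defined over $F'$. For each $d\in\{3,p,3p\}$, it therefore has an isogeny factor $J_d$ over $F'$ of dimension $[\bbQ(\zeta_d)^+:\bbQ]$, with real multiplication by $\bbQ(\zeta_d)^+$. Put $J_1=B_t$. On $G_{F(\zeta_n)}$, the two-dimensional representations attached to $J_d$ are the eigenspaces in $H^1(C_t)$ of the characters of $\mu_n$ of order $d$.

By freeness, characters congruent modulo $l$ give the same residual representation of $G_{F(\zeta_n)}$. So we have congruences
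\[ J_3\equiv J_{3p}\pmod p,\qquad J_{3p}\equiv J_p\pmod3,\qquad J_p\equiv J_1\pmod p. \]
These three residual representations, and that of $J_3$ modulo $5$, are absolutely irreducible on $G_{F(\zeta_{5n})}$. For $J_1$ this holds because $\SL_2(\bbF_p)$ is perfect. In the other cases the image contains non-trivial upper and lower unipotent matrices, since $2-\zeta_3-\zeta_3^{-1}=3$ and $2-\zeta_p-\zeta_p^{-1}$ is a unit away from $p$. It follows that each congruence holds on $G_{F'}$, after a twist by a character of $\Gal(F(\zeta_n)/F')$.

By results 1 and 2, the elliptic curve $J_3$ is modular over $F'$. Three further applications of result 1 show in turn that $J_{3p}$, $J_p$ and $J_1$ are modular over $F'$. Twisting and soluble descent give the modularity of $E$.
\end{proof}

\end{document}
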